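\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Ee}{\mathbb{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\tT}{\mathbf{t}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}

\title[Calder\'on's problem for H\"older conductivities]{Calder\'on's problem for H\"older conductivities in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Dirichlet-to-Neumann map of a bounded Lipschitz domain in $\R^3$ determines every scalar conductivity of class $C^\alpha$, $\alpha>10/11$. Such a conductivity need not have a gradient. We treat its rough part as a highly oscillatory perturbation, which is small in operator norm for most complex frequencies. The self-interaction of this perturbation creates an effective potential that can diverge with the frequency. Comparing it with the linear term shows that the ratio of two conductivities with the same data is smoother than they are assumed to be. The divergences then cancel.
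\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

Electrical impedance tomography images the interior of a body from voltages and currents measured on its surface. Real materials vary on many scales, so one would like to know how much roughness the method tolerates. Calder\'on \cite{Ca} asked whether the measurements determine the conductivity. In the plane they do, for all conductivities bounded above and below \cite{AP}. In dimension three, the general uniqueness theorems that we know of all require one full derivative \cite{HT,Ha,CR}. This paper goes below one derivative.

Let $\Omega\subset\R^3$ be a bounded Lipschitz domain and let $\gamma$ be a positive continuous function on $\overline\Omega$. A voltage $\varphi\in H^{1/2}(\partial\Omega)$ induces the solution $u\in H^1(\Omega)$ of
\begin{equation*}
\dv(\gamma\nabla u)=0 \ \text{ in } \Omega, \qquad u|_{\partial\Omega}=\varphi .
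\end{equation*}
The measurements are encoded in the Dirichlet-to-Neumann map $\Lambda_\gamma$, defined by
\begin{equation*}
\lr{\Lambda_\gamma\varphi, v|_{\partial\Omega}}=\int_\Omega\gamma\nabla u\cdot\nabla v\,dx, \qquad v\in H^1(\Omega).
\end{equation*}

\subsection{Results}

\begin{theorem}\label{thm:1}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain and $\alpha>10/11$. If $\gamma_1,\gamma_2\in C^\alpha(\overline\Omega)$ are positive and $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $\gamma_1=\gamma_2$.
\end{theorem}

No smallness or structure is assumed. In particular, the conductivities may be nowhere differentiable. They may be rougher still if their ratio is known to be regular:

\begin{theorem}\label{thm:2}
Let $3/4<\alpha<1$ and let $\gamma_1,\gamma_2\in C^\alpha(\overline\Omega)$ be positive, with $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$. If $\1_\Omega\log(\gamma_1/\gamma_2)\in H^s(\R^3)$ for some $s>2-\alpha$, then $\gamma_1=\gamma_2$.
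\end{theorem}

We deduce Theorem \ref{thm:1} by showing that, for $\alpha>10/11$, the equality of the measurements forces this regularity. Both results rest on complex geometrical optics solutions, which exist for most frequencies.

\begin{theorem}\label{thm:3}
Let $3/4<\alpha<1$ and $\gamma=e^{2h}$, where $h\in C^\alpha(\R^3,\R)$ is supported in $B(0,1/2)$. Let $N$ be a large power of $2$. Choose $\tau\in[N,3N]$ and an orthonormal pair $(\omega,\omega')$ uniformly and independently. With probability at least $1-CN^{3-4\alpha}\log^6N$, the equation $\dv(\gamma\nabla u)=0$ has a solution $u\in H^1_{\rm loc}(\R^3)$ of the form
\begin{equation*}
u=\gamma^{-1/2}e^{\tau(\omega+i\omega')\cdot x}(1+\Psi), \qquad \|\Psi\|_{L^2(B(0,1))}\le CN^{-1/2}.
\end{equation*}
\end{theorem}

\subsection{Interpretation and comments}

For smooth $\gamma=e^{2h}$, the conductivity equation is equivalent to a Schr\"odinger equation with potential $q=\Delta h+|\nabla h|^2$. If $h$ is only H\"older continuous, the part of $\Delta h$ at frequency $N$ is a highly oscillatory potential whose amplitude can reach $N^{2-\alpha}$. This raises two difficulties as soon as $\alpha<1$.

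First, the Green operator at a complex frequency of size $N$ gains only a factor $N^{-1}$, so a pointwise bound on the potential does not make the Born series converge. However, this gain is so weak only near the characteristic set. In dimension three that set is a circle, and a fixed oscillation rarely couples two of its points when the circle is chosen at random. This is where we use the dimension.

Second, constructive interference between the oscillations creates an effective potential, of size up to $N^{2-2\alpha}$. It can dominate any fixed Fourier coefficient of $q$, so one cannot simply let $N\to\infty$. But this bound holds in $L^2$, after averaging. The effective potential is therefore too weak to imitate an oscillation of frequency $\nu$ and amplitude $\nu^{2-\alpha}$, provided that $\nu$ is a suitable power of $N$. Two conductivities with the same data must then have almost the same oscillations at frequency $\nu$. Since this holds for every large $\nu$, they also create almost the same effective potential.

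The exponent $10/11$ comes from the choice $N=\nu^5$. We do not claim that it is optimal, and we make no claim in dimensions four and higher.

\subsection{Relation to existing work}

Sylvester--Uhlmann \cite{SU} proved uniqueness for smooth conductivities in dimension $d\geq3$. Nachman \cite{Na} and Novikov \cite{No} gave reconstructions based on the scattering transform that we use below. The regularity was lowered to about $3/2$ derivatives in \cite{Br,PPU,BT}. Haberman--Tataru \cite{HT} reached $C^1$ conductivities, and Lipschitz ones close to a constant. Haberman \cite{Ha} treated $W^{1,d}$ for $d=3,4$. Caro--Rogers \cite{CR} treated all Lipschitz conductivities, which confirmed a conjecture of Uhlmann. See \cite{HKL,PV} for later progress when $d\ge5$.

The closest results are \cite{Ha} and \cite{CR}. Theorem \ref{thm:1} contains the three-dimensional case of \cite{CR}. It is not comparable with \cite{Ha}, which allows unbounded gradients but requires the gradient to exist. To our knowledge, it is the first uniqueness theorem in dimension three for a whole H\"older class of exponent less than one.

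Our approach comes from the work of Drouot \cite{Dr} on resonances of random highly oscillatory potentials. Following Golowich--Weinstein \cite{GW}, that paper measures an oscillatory potential by its norm as an operator $H^s\to H^{-s}$. It shows, through Hilbert--Schmidt bounds, that this norm is small with high probability. It then expands the spectral data and compares a linear term with a quadratic effective potential, all further terms being negligible. We follow the same plan. Here the medium is deterministic, and the randomness is put in the probing wave.

The spaces $X^{\pm1/2}$ and the idea of averaging over the complex frequency are due to Haberman--Tataru \cite{HT}. Operator norms in these spaces were averaged over rotations in \cite{Ha}. Our regularity step is related to the recovery of singularities from the Born approximation, see P\"aiv\"arinta--Somersalo \cite{PS}.

\subsection{Strategy of proof}

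In \S\ref{sec:2} we write the conductivity equation as a perturbation $Q$ of a conjugated Laplacian. When $Q$ is small, $\Lambda_\gamma$ determines a number $\tT$ attached to each chord $k$ of the characteristic circle, and
\begin{equation}\label{eq:exp}
\tT=-|k|^2\hat h(k)+A(k)+B+R .
\end{equation}
Here $A$ is explicit, $B$ is quadratic in $h$, and $R$ is a remainder.

In \S\ref{sec:3} we fix $k$ and choose at random a circle having $k$ as a chord. For most $k$, the operator $Q$ is small with high probability and $R$ is negligible. We compute the symbol of the expectation of $B$ exactly, and bound this expectation in $L^2(dk)$.

In \S\ref{sec:4} we use \eqref{eq:exp} twice. Letting $N\to\infty$ with $k$ fixed gives Theorem \ref{thm:2}. Taking $N\sim|k|^5$ gives the regularity needed for Theorem \ref{thm:1}.

\section{Deterministic tools}\label{sec:2}

From now on $3/4<\alpha<1$, $N$ is a large power of $2$, and $\gamma=e^{2h}$ with $h\in C^\alpha(\R^3,\R)$ supported in $B(0,1/2)$. Constants may depend on $\alpha$, on $\|h\|_{C^\alpha}$ and on fixed cutoffs, but not on $N$ or on the frequency parameters. We write $\hat w(\xi)=\int e^{-i\xi\cdot x}w\,dx$. The pairing $\lr{F,w}=\int Fw$ is bilinear, and a superscript $t$ denotes the transpose.

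The first lemma reduces Theorems \ref{thm:1} and \ref{thm:2} to this setting. It is classical, see \cite{KV,Br2}, and we include a short proof.

\begin{lem}\label{lem:ext}
Let $\gamma_1,\gamma_2\in C^\alpha(\overline\Omega)$ be positive, with $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$. After a dilation, we can write $\gamma_j=e^{2h_j}|_{\Omega}$, where $h_1,h_2\in C^\alpha(\R^3,\R)$ are supported in $B(0,1/2)$ and coincide outside $\Omega$.
\end{lem}

\begin{proof}
Suppose that $\gamma_1>\gamma_2$ at some $x_0\in\partial\Omega$. Take real $\varphi_n$ of norm one in $H^{1/2}(\partial\Omega)$, supported in $B(x_0,1/n)$, and let $u_n$ be the corresponding solutions for $\gamma_1$. Since $\varphi_n\rightharpoonup0$, we have $u_n\to0$ in $L^2(\Omega)$. By Caccioppoli's inequality, $\nabla u_n\to0$ in $L^2$ outside any neighborhood of $x_0$. On the other hand $\|u_n\|_{H^1}\geq c$. The Dirichlet principle then gives, for large $n$,
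\begin{equation*}
0=\lr{(\Lambda_{\gamma_1}-\Lambda_{\gamma_2})\varphi_n,\varphi_n}\geq\int_\Omega(\gamma_1-\gamma_2)|\nabla u_n|^2\,dx>0,
\end{equation*}
a contradiction. By symmetry, $\gamma_1=\gamma_2$ on $\partial\Omega$.

Dilate so that $\overline\Omega\subset B(0,1/4)$, and extend $\frac12\log\gamma_1$ to a $C^\alpha$ function $h_1$ supported in $B(0,1/2)$. Then $h_2=h_1+\frac12\1_\Omega\log(\gamma_2/\gamma_1)$ is also of class $C^\alpha$.
\end{proof}

We have $\|h(\cdot+y)-h\|\le C|y|^\alpha$ both in $L^2$ and in $L^\infty$. Hence a smooth Littlewood--Paley piece of $h$ at frequency $\mu\geq1$ is $O(\mu^{-\alpha})$ in both norms. In particular $h\in H^s$ for all $s<\alpha$, and
\begin{equation}\label{eq:h}
\int\min(|\eta|,N)^2|\hat h(\eta)|^2\,d\eta\le CN^{2-2\alpha}.
\end{equation}
Inserting a factor $\log(N+|\eta|)$ in the integral costs a factor $\log N$.

Fix an even real function $\phi\in C_0^\infty(B(0,1))$ with integral $1$, and set
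\begin{equation*}
h^\flat=N^3\phi(N\cdot)*h,\qquad h^\sharp=h-h^\flat,\qquad b=\nabla h^\flat,\qquad g=e^{2h^\sharp}-1 .
\end{equation*}
These functions are supported in $B(0,1)$, and
\begin{equation}\label{eq:coef}
|h^\sharp|+|g|\le CN^{-\alpha},\qquad |g-2h^\sharp|\le CN^{-2\alpha},\qquad |b|\le CN^{1-\alpha}.
\end{equation}
Moreover $\widehat{h^\sharp}=\sigma\hat h$, where $\sigma(\eta)=1-\hat\phi(\eta/N)$ satisfies $|\sigma(\eta)|\le C\min(1,|\eta|^2/N^2)$.

Let $\omega$ be a unit vector, $\tau\in[N,3N]$ and $\nabla_\pm=\nabla\pm\tau\omega$. The symbol of $\nabla_+\cdot\nabla_+$ is
\begin{equation*}
p(\xi)=(\tau\omega+i\xi)\cdot(\tau\omega+i\xi)=\tau^2-|\xi|^2+2i\tau\,\omega\cdot\xi .
\end{equation*}
It vanishes on the circle $\CC=\{\xi\perp\omega,\ |\xi|=\tau\}$. Let $d(\xi)$ be the distance from $\xi$ to $\CC$, and let $\xi^\perp$ be the component of $\xi$ orthogonal to $\omega$. The factorization $p=(\tau+i\omega\cdot\xi-|\xi^\perp|)(\tau+i\omega\cdot\xi+|\xi^\perp|)$ gives
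\begin{equation}\label{eq:p}
|p(\xi)|\simeq(N+|\xi|)\,d(\xi),\qquad N+|p(\xi)|\simeq(N+|\xi|)(1+d(\xi)).
\end{equation}

If $u=e^{-h^\flat+\tau\omega\cdot x}w$ and $u'=e^{-h^\flat-\tau\omega\cdot x}w'$, then
\begin{equation*}
\gamma\nabla u\cdot\nabla u'=(1+g)\big(\nabla_+w\cdot\nabla_-w'-b\cdot\nabla(ww')+|b|^2ww'\big).
\end{equation*}
So for $u\in H^1_{\rm loc}$, the equation $\dv(\gamma\nabla u)=0$ is equivalent to
\begin{equation}\label{eq:w}
p(D)w=Qw,\qquad Q=Q_1+Q_2,
\end{equation}
where
\begin{align*}
\lr{Q_1w,w'}&=\int 2h^\sharp\,\nabla_+w\cdot\nabla_-w'-b\cdot\nabla(ww')\,dx,\\
\lr{Q_2w,w'}&=\int(g-2h^\sharp)\nabla_+w\cdot\nabla_-w'-gb\cdot\nabla(ww')+(1+g)|b|^2ww'\,dx .
\end{align*}
The operator $Q_1$ is linear in $h$. Both operators are small from $H^1$ to $H^{-1}$, for the norms
\begin{equation*}
\|w\|_{\pm1}=\|(N+|\xi|)^{\pm1}\hat w\|_{L^2}.
\end{equation*}

\begin{lem}\label{lem:Q}
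$(i)$ We have $\|Q_1w\|_{-1}\le CN^{-\alpha}\|w\|_1$ and $\|Q_2w\|_{-1}\le CN^{-2\alpha}\|w\|_1$. The same bounds hold for the transposes.

$(ii)$ For $\xi,\xi'\in\R^3$ and $\eta=\xi'-\xi$,
\begin{equation}\label{eq:m}
\lr{Q_1e^{i\xi\cdot x},e^{-i\xi'\cdot x}}=m(\xi',\xi)\hat h(\eta),\qquad m(\xi',\xi)=-|\eta|^2-\sigma(\eta)\big(p(\xi)+p(\xi')\big).
\end{equation}
The function $m$ is symmetric. If $|\xi|,|\xi'|\le4N$, then $|m|\le C|\eta|^2$. If $\xi\in\CC$, then $|m|\le C|\eta|\min(|\eta|,N)$.

$(iii)$ If $\xi,\xi'\in\CC$ and $k=\xi'-\xi$, then $\lr{Qe^{i\xi\cdot x},e^{-i\xi'\cdot x}}=-|k|^2\hat h(k)+A(k)$, where
\begin{equation}\label{eq:A}
A(k)=\int\Big(-\frac{|k|^2}2(g-2h^\sharp)+i\,g\,b\cdot k+(1+g)|b|^2\Big)e^{-ik\cdot x}\,dx .
\end{equation}
\end{lem}

\begin{proof}
Part $(i)$ follows from \eqref{eq:coef}. For the plane waves in $(ii)$,
\begin{equation*}
2\nabla_+w\cdot\nabla_-w'=-\big(|\eta|^2+p(\xi)+p(\xi')\big)e^{-i\eta\cdot x},\qquad -\int b\cdot\nabla(ww')\,dx=-|\eta|^2(1-\sigma(\eta))\hat h(\eta).
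\end{equation*}
This gives \eqref{eq:m} and $(iii)$. The first bound on $m$ follows from $|\sigma|\le C|\eta|^2/N^2$. If $\xi\in\CC$, then $p(\xi')=-|\eta|^2+2i(\tau\omega+i\xi)\cdot\eta$. Hence $m=-\hat\phi(\eta/N)|\eta|^2-2i\sigma(\eta)(\tau\omega+i\xi)\cdot\eta$, which gives the second bound.
\end{proof}

We next recall the spaces of \cite{HT}. They consist of tempered distributions with locally integrable Fourier transform, and their norms are
\begin{equation*}
\|w\|_{X^{\pm1/2}}=\|(N+|p|)^{\pm1/2}\hat w\|_{L^2},\qquad \|w\|_{\dot X^{\pm1/2}}=\||p|^{\pm1/2}\hat w\|_{L^2}.
\end{equation*}
Since $|p|$ is even, they are dual to one another for our pairing. The multiplier $G=p(D)^{-1}$ and its transpose are isometries from $\dot X^{-1/2}$ to $\dot X^{1/2}$. Fix $\chi\in C_0^\infty(\R^3)$ equal to $1$ on $B(0,2)$, so that $Q_j=\chi Q_j\chi$.

\begin{lem}\label{lem:X}
The following estimates hold, and \eqref{eq:X3} also holds for $G^t$:
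\begin{gather}
\|\chi F\|_{\dot X^{-1/2}}\le C\|F\|_{X^{-1/2}},\qquad \|\chi w\|_{X^{1/2}}\le C\|w\|_{\dot X^{1/2}},\label{eq:X1}\\
\|w\|_1\le CN^{1/2}\|w\|_{X^{1/2}},\qquad \|F\|_{X^{-1/2}}\le CN^{1/2}\|F\|_{-1},\label{eq:X2}\\
\|\chi GF\|_1^2\le C\int\frac{(N+|\xi|)^2|\hat F(\xi)|^2}{|p(\xi)|(N+|p(\xi)|)}\,d\xi .\label{eq:X3}
\end{gather}
\end{lem}

\begin{proof}
The estimates \eqref{eq:X1} are \cite[Lemma 2.2]{HT}; we recall the argument. By \eqref{eq:p}, the integral of $1/|p|$ over the unit cube centered at $\xi$ is at most
\begin{equation*}
C(N+|p(\xi)|)^{-1}\le C(1+|\xi-\eta|)^2(N+|p(\eta)|)^{-1}
\end{equation*}
for every $\eta$. Hence $\int|\hat\chi(\xi-\eta)||p(\xi)|^{-1}d\xi\le C(N+|p(\eta)|)^{-1}$. The Cauchy--Schwarz inequality gives the first bound in \eqref{eq:X1}, and the second is its dual.

The bounds \eqref{eq:X2} follow from \eqref{eq:p} and $N+|\xi|\le4N(1+d(\xi))$. For \eqref{eq:X3}, split $\hat F$ according to whether $|p|>N$ or $|p|\le N$. For the first part, use that $\chi$ is a bounded multiplier for $\|\cdot\|_1$. For the second, \eqref{eq:X1} and \eqref{eq:X2} give the bound $CN\int_{|p|\le N}|\hat F|^2/|p|$, which suffices.
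\end{proof}

By \eqref{eq:X1}, there is a constant $c_0>0$ such that
\begin{equation}\label{eq:good}
\|Q\|_{X^{1/2}\to X^{-1/2}}\le c_0
\end{equation}
implies $\|GQ\|_{\dot X^{1/2}\to\dot X^{1/2}}\le1/2$. We call $(\omega,\tau)$ \emph{good} for $h$ if \eqref{eq:good} holds, and \emph{bad} otherwise.

Given $\xi_\pm\in\CC$, set
\begin{equation*}
k=\xi_+-\xi_-,\qquad e_-=e^{i\xi_-\cdot x},\qquad e_+=e^{-i\xi_+\cdot x}.
\end{equation*}
If $(\omega,\tau)$ is good, there is a unique $w\in e_-+\dot X^{1/2}$ with $w=e_-+GQw$. It belongs to $H^1_{\rm loc}$, and it is the only solution of \eqref{eq:w} in $e_-+\dot X^{1/2}$. The scattering transform is
\begin{equation*}
\tT=\lr{Qw,e_+}=\widehat{Qw}(\xi_+).
\end{equation*}
When two conductivities are involved, we distinguish the associated objects by superscripts $(1)$ and $(2)$.

\begin{lem}\label{lem:t}
Let $h_1,h_2$ be as in Lemma \ref{lem:ext}. If $(\omega,\tau)$ is good for both, then $\tT^{(1)}=\tT^{(2)}$.
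\end{lem}

\begin{proof}
Let $u=e^{-h_1^\flat+\tau\omega\cdot x}w^{(1)}$, which solves the equation with conductivity $e^{2h_1}$ on $\R^3$. Let $\tilde u$ be equal to $u$ outside $\Omega$, and equal inside $\Omega$ to the solution for $\gamma_2$ with the same trace. Since $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$ and $h_1=h_2$ outside $\Omega$, we have $\dv(e^{2h_2}\nabla\tilde u)=0$ on $\R^3$. Thus $\tilde w=e^{h_2^\flat-\tau\omega\cdot x}\tilde u$ solves $p(D)\tilde w=Q^{(2)}\tilde w$.

The difference $\tilde w-w^{(1)}$ is a compactly supported $H^1$ function, so it lies in $\dot X^{1/2}$. By uniqueness, $\tilde w=w^{(2)}$. Therefore
\begin{equation*}
\tT^{(1)}-\tT^{(2)}=p(\xi_+)\,\widehat{(w^{(1)}-\tilde w)}(\xi_+)=0. \qedhere
\end{equation*}
\end{proof}

To state the expansion of $\tT$, define
\begin{equation}\label{eq:B}
B[f_1,f_2]=\frac1{(2\pi)^3}\int\frac{m(\xi_+,\xi)\,m(\xi,\xi_-)}{p(\xi)}\,\hat f_1(\xi-\xi_-)\hat f_2(\xi_+-\xi)\,d\xi
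\end{equation}
and the nonnegative numbers $y_\pm$ given by
\begin{equation*}
y_\pm^2=\int\frac{(N+|\xi|)^2\,|m(\xi,\xi_\pm)|^2\,|\hat h(\xi-\xi_\pm)|^2}{|p(\xi)|(N+|p(\xi)|)}\,d\xi .
\end{equation*}

\begin{lem}\label{lem:exp}
If $(\omega,\tau)$ is good, then \eqref{eq:exp} holds with $B=B[h,h]$ and
\begin{equation*}
|R|\le CN^{1-2\alpha}\big(N^{2-2\alpha}+y_-^2+y_+^2\big).
\end{equation*}
Moreover $\|w-e_-\|_{L^2(B(0,1))}\le CN^{-\alpha}(N^{1-\alpha}+y_-)$.
\end{lem}

\begin{proof}
Set $z_\pm=N^{1-\alpha}+y_\pm$ and
\begin{equation*}
\psi_-=GQ_1e_-,\quad \psi_+=G^tQ_1^te_+,\quad S_-=Q_2e_-+Q\psi_-,\quad S_+=Q_2^te_++Q^t\psi_+ .
\end{equation*}
By \eqref{eq:m} and \eqref{eq:X3}, $\|\chi\psi_\pm\|_1\le Cy_\pm$. Since $\|\chi e_\pm\|_1\le CN$, Lemma \ref{lem:Q}$(i)$ gives $\|S_\pm\|_{-1}\le CN^{-\alpha}z_\pm$.

Write $w=e_-+\psi_-+\psi$. Then $\psi=G(S_-+Q\psi)$, so by \eqref{eq:X1} and \eqref{eq:X2},
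\begin{equation*}
\|\psi\|_{\dot X^{1/2}}\le2\|S_-\|_{\dot X^{-1/2}}\le CN^{1/2-\alpha}z_-,\qquad \|\chi\psi\|_1\le CN^{1-\alpha}z_- .
\end{equation*}
As $\|\cdot\|_{L^2}\le CN^{-1}\|\cdot\|_1$, this proves the bound on $w-e_-$. The equation for $\psi$ also gives
\begin{equation*}
\lr{Q\psi,e_+}=\lr{\psi,Q_2^te_+}+\lr{S_-+Q\psi,\psi_+}=\lr{S_-,\psi_+}+\lr{\psi,S_+}.
\end{equation*}
Therefore
\begin{equation*}
\tT=\lr{Qe_-,e_+}+\lr{Q_1\psi_-,e_+}+\Big(\lr{Q_2\psi_-,e_+}+\lr{S_-,\psi_+}+\lr{\psi,S_+}\Big).
\end{equation*}
The first term is computed in Lemma \ref{lem:Q}$(iii)$, and the second is $B[h,h]$. The three terms in parentheses are bounded by $CN^{1-2\alpha}y_-$, $CN^{-\alpha}z_-y_+$ and $CN^{1-2\alpha}z_-z_+$ respectively. Their sum is thus $O(N^{1-2\alpha}z_-z_+)$.
\end{proof}

\section{Large $N$ estimates for a random circle}\label{sec:3}

\subsection{Probabilistic tools}

We use two ways of choosing the circle.

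A random triple $(\omega,\tau,\xi_0)$ is called \emph{isotropic} if $\tau\in[N,3N]$ has density at most $C/N$ and, given $\tau$, the pair $(\omega,\xi_0/\tau)$ is uniformly distributed among orthonormal pairs.

The second way prescribes a chord $k$, with $0<|k|\le N$. Choose $\omega$ uniformly on the unit circle orthogonal to $k$. Independently, choose $\rho$ so that $\rho/N$ has a fixed smooth density, compactly supported in $(1,2)$. Let $\Phi$ be the distribution function of $\rho/N$. Set
\begin{equation*}
\omega'=\frac{k}{|k|}\times\omega,\qquad \tau=\sqrt{\rho^2+|k|^2/4},\qquad \xi_\pm=\rho\,\omega'\pm\frac k2 .
\end{equation*}
Then $\xi_\pm\in\CC$ and $\xi_+-\xi_-=k$. We write $\Pp_k$ and $\Ee_k$ for the corresponding probability and expectation. If $k$ is itself uniformly distributed on a sphere centered at $0$, then by rotation invariance both triples $(\omega,\tau,\xi_\pm)$ are isotropic.

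\begin{lem}\label{lem:iso}
If $(\omega,\tau,\xi_0)$ is isotropic, then for all $\eta\neq0$ and $\ell>0$,
\begin{equation*}
\Pp\big(|p(\xi_0+\eta)|\le\ell\big)\le\frac{C\ell^2}{|\eta|^2(N+|\eta|)^2}.
\end{equation*}
\end{lem}

\begin{proof}
We have $p(\xi_0+\eta)=-|\eta|^2+2N|\eta|Z$, where $Z=(\tau/N)(\theta_1+i\theta_2)$ and $\theta$ is uniform on the unit sphere, independent of $\tau$. The variable $\theta_1+i\theta_2$ has density $(2\pi)^{-1}(1-|z|^2)^{-1/2}$ on the unit disk. Hence $|Z|\le 3$, and the density of $Z$ is at most
\begin{equation*}
C\int_{\max(1,|z|)}^3\frac{dt}{t\sqrt{t^2-|z|^2}}\le C .
\end{equation*}
This proves the lemma for $|\eta|\le12N$. For $|\eta|>12N$, it follows from $|p(\xi_0+\eta)|\geq|\eta|^2/2$.
\end{proof}

Given $k$ and $\eta$, we write
\begin{equation*}
\eta'=k-\eta,\qquad \kappa=\eta\cdot\eta',\qquad r=\frac{|\eta\times k|}{|k|}.
\end{equation*}
Since $\eta\times\eta'=\eta\times k$, we have
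\begin{equation}\label{eq:pyth}
\kappa^2+|k|^2r^2=|\eta|^2|\eta'|^2 .
\end{equation}

\begin{lem}\label{lem:cond}
Let $\eta\notin\R k$ and $p=p(\xi_-+\eta)$. For every event $\Aa$,
\begin{equation}\label{eq:weak}
\Ee_k\frac{\1_\Aa}{|p|}\le\frac{C\,\Pp_k(\Aa)^{1/2}}{|\eta||\eta'|}.
\end{equation}
Moreover,
\begin{equation}\label{eq:mean}
\Ee_k\,p=\kappa,\qquad \Ee_k\frac1p=\frac{\sgn\kappa}{|\eta||\eta'|}\,\Phi\Big(\frac{|\kappa|}{2rN}\Big).
\end{equation}
\end{lem}

\begin{proof}
For an angle $\theta$ that is uniform and independent of $\rho$,
\begin{equation*}
p=\kappa-2r(\rho\cos\theta-i\tau\sin\theta).
\end{equation*}
This gives $\Ee_kp=\kappa$.

The map $(\rho,\theta)\mapsto(\rho\cos\theta,\tau\sin\theta)$ is injective, and its Jacobian is at least $\rho^2/\tau\geq N/2$. Hence $\Pp_k(|p|\le\ell)\le C\ell^2/(Nr)^2$. If $|\kappa|\geq12Nr$, we also have $|p|\geq|\kappa|/2$. Since $|\eta||\eta'|\le|\kappa|+Nr$ by \eqref{eq:pyth}, in all cases
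\begin{equation*}
\Pp_k(|p|\le\ell)\le\frac{C\ell^2}{|\eta|^2|\eta'|^2}.
\end{equation*}
Integrating $\Pp_k(\Aa\cap\{1/|p|>t\})$ over $t>0$ gives \eqref{eq:weak}.

Now fix $\rho\neq|\kappa|/(2r)$ and put $z=e^{i\theta}$. Then $p=P(z)/z$, where
\begin{equation*}
P(z)=r(\tau-\rho)z^2+\kappa z-r(\tau+\rho).
\end{equation*}
The mean of $1/p$ in $\theta$ is the sum of the residues of $1/P$ in the unit disk. The polynomial $P$ has one positive and one negative root, and $P(\pm1)=\pm\kappa-2r\rho$. So there is no root in the disk if $|\kappa|<2r\rho$. Otherwise there is exactly one, and it has the sign of $\kappa$. At that root, by \eqref{eq:pyth},
\begin{equation*}
P'=\sgn\kappa\,\sqrt{\kappa^2+4r^2(\tau^2-\rho^2)}=\sgn\kappa\;|\eta||\eta'| .
\end{equation*}
Averaging over $\rho$ gives \eqref{eq:mean}.
\end{proof}

\subsection{Estimates on operator norms}

Lemma \ref{lem:Q}$(i)$ and \eqref{eq:X2} only bound the norm in \eqref{eq:good} by $CN^{1-\alpha}$, which is large. The loss comes from frequencies close to $\CC$. There we use the Hilbert--Schmidt norm instead.

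\begin{lem}\label{lem:bad}
If $(\omega,\tau,\xi_0)$ is isotropic, then $(\omega,\tau)$ is bad with probability at most $CN^{3-4\alpha}\log^6N$.
\end{lem}

\begin{proof}
All operator norms in this proof are from $X^{1/2}$ to $X^{-1/2}$. The norm of $Q_2$ is $O(N^{1-2\alpha})$, which tends to $0$. It remains to estimate $Q_1$.

Partition frequency space into the sets $\Gamma_1=\{d\le1\}$, $\Gamma_\lambda=\{\lambda/2<d\le\lambda\}$ for dyadic $1<\lambda<N$, and $\Gamma_N=\{d>N/2\}$. Let $P_\lambda$ be the sharp Fourier projection on $\Gamma_\lambda$. By \eqref{eq:p}, $\|P_\lambda w\|_1\le C(N/\lambda)^{1/2}\|w\|_{X^{1/2}}$. So Lemma \ref{lem:Q}$(i)$ gives
\begin{equation*}
\|P_\mu Q_1P_\lambda\|\le CN^{1-\alpha}(\lambda\mu)^{-1/2}.
\end{equation*}
Let $L=N^{2-2\alpha}\log^5N$, which is less than $N/4$ for large $N$. The blocks with $\lambda\mu\geq L$ contribute at most $C(\log N)^{-1/2}$ in total.

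Let $K$ be the sum of the other blocks. On these, $|\xi|,|\xi'|\le4N$, and $N+|p|\simeq N\lambda$ on $\Gamma_\lambda$. By Lemma \ref{lem:Q}$(ii)$,
\begin{equation}\label{eq:HS}
\|K\|_{\rm HS}^2\le C\sum_{\lambda\mu<L}\frac1{N^2\lambda\mu}\int_{|\eta|\le8N}|\eta|^4|\hat h(\eta)|^2\,\big|\Gamma_\lambda\cap(\Gamma_\mu-\eta)\big|\,d\eta .
\end{equation}
We estimate the expected volume of the intersection. By symmetry we may assume $\lambda\le\mu$. If $\xi$ belongs to the intersection and $\xi_0$ is the nearest point of $\CC$, then $d(\xi_0+\eta)\le2\mu$, so $|p(\xi_0+\eta)|\le CN\mu$. The volume is therefore at most $C\lambda^2N$ times the proportion of points $\xi_0\in\CC$ with this property. Lemma \ref{lem:iso} yields
\begin{equation*}
\Ee\,\big|\Gamma_\lambda\cap(\Gamma_\mu-\eta)\big|\le\frac{CN\lambda^2\mu^2}{|\eta|^2}.
\end{equation*}
We insert this in \eqref{eq:HS} and use \eqref{eq:h}:
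\begin{equation*}
\Ee\|K\|_{\rm HS}^2\le CN^{1-2\alpha}\sum_{\lambda\mu<L}\lambda\mu\le CN^{1-2\alpha}L\log N=CN^{3-4\alpha}\log^6N .
\end{equation*}
For large $N$, a bad pair satisfies $\|K\|_{\rm HS}\geq c_0/2$. Markov's inequality concludes the proof.
\end{proof}

\subsection{Estimates on the terms in \eqref{eq:exp}}

We start with the remainder.

\begin{lem}\label{lem:y}
If $(\omega,\tau,\xi_\pm)$ is isotropic, then $\Ee\,y_\pm^2\le CN^{2-2\alpha}\log N$.
\end{lem}

\begin{proof}
Put $\xi=\xi_\pm+\eta$ and $D=|\eta|(N+|\eta|)$. Lemma \ref{lem:iso} and a dyadic decomposition of the values of $|p(\xi)|$ give
\begin{equation*}
\Ee\frac1{|p(\xi)|(N+|p(\xi)|)}\le\frac{C}{D^2}\Big(1+\log\Big(1+\frac DN\Big)\Big)\le\frac{C\log(N+|\eta|)}{D^2}.
\end{equation*}
By Lemma \ref{lem:Q}$(ii)$, $(N+|\xi|)|m(\xi,\xi_\pm)|\le CD\min(|\eta|,N)$. The result follows from \eqref{eq:h}, with the extra logarithm.
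\end{proof}

We turn to the quadratic term, and change variables to $\eta=\xi-\xi_-$ in \eqref{eq:B}. By Lemma \ref{lem:Q}$(ii)$ and \eqref{eq:weak}, for every event $\Aa$,
\begin{equation}\label{eq:Bbad}
\Ee_k\big(\1_\Aa|B[f_1,f_2]|\big)\le C\,\Pp_k(\Aa)^{1/2}\int\min(|\eta|,N)\min(|\eta'|,N)\,|\hat f_1(\eta)||\hat f_2(\eta')|\,d\eta .
\end{equation}
By \eqref{eq:m}, the symbol in \eqref{eq:B} equals $(|\eta|^2+\sigma(\eta)p)(|\eta'|^2+\sigma(\eta')p)/p$. Hence \eqref{eq:mean} gives
\begin{gather}
\Ee_kB[f_1,f_2]=\frac1{(2\pi)^3}\int(M_1+M_2)(\eta,k)\,\hat f_1(\eta)\hat f_2(\eta')\,d\eta,\label{eq:Bmean}\\
M_1=\sgn\kappa\;|\eta||\eta'|\,\Phi\Big(\frac{|\kappa|}{2rN}\Big),\qquad M_2=|\eta|^2\sigma(\eta')+|\eta'|^2\sigma(\eta)+\kappa\,\sigma(\eta)\sigma(\eta').\notag
\end{gather}
The argument for \eqref{eq:Bbad} also shows that $|M_1+M_2|\le C|\eta||\eta'|$.

The function $k\mapsto\Ee_kB[h,h]$ plays the role of the Fourier transform of the effective potential. By \eqref{eq:Bbad} and \eqref{eq:h}, it is $O(N^{2-2\alpha})$ pointwise. The next lemma gives the same bound in $L^2$ on the shell
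\begin{equation*}
\Sigma_\nu=\{\nu\le|k|\le2\nu\},
\end{equation*}
with no loss from the volume of the shell.

\begin{lem}\label{lem:eff}
If $\nu$ is a large power of $2$ and $N=\nu^5$, then $\|\Ee_kB[h,h]\|_{L^2(\Sigma_\nu)}\le CN^{2-2\alpha}$.
\end{lem}

\begin{proof}
Split \eqref{eq:Bmean} with a smooth partition of unity in $\eta$. One piece is supported in $|\eta|\le16\nu$. The others are supported in $\mu/2\le|\eta|\le2\mu$, for dyadic $\mu\geq16\nu$. Since $\Phi$ vanishes on $[0,1]$ and $|\kappa|\le|\eta||\eta'|$,
\begin{equation}\label{eq:cone}
M_1(\eta,k)\neq0\ \Longrightarrow\ \sin\angle(\eta,k)=\frac r{|\eta|}\le\frac{|\eta'|}{2N}.
\end{equation}

\textbf{Step 1.} Consider the piece $|\eta|\le16\nu$. There $|M_2|\le C\nu^4N^{-2}$, so $M_2$ contributes $O(\nu^{11/2}N^{-2})$ in $L^2(\Sigma_\nu)$. Also $|M_1|\le C\nu^2$. For fixed $\eta$, \eqref{eq:cone} confines $k$ to a subset of $\Sigma_\nu$ of volume $O(\nu^5N^{-2})$. By the Cauchy--Schwarz inequality in $\eta$, $M_1$ contributes $O(\nu^{9/2}N^{-1})$. Both contributions are $O(1)$.

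\textbf{Step 2.} We record a standard bilinear estimate. Suppose that $M(\eta,k)=\iint W(y,z)e^{-i\eta\cdot y-ik\cdot z}\,dy\,dz$. Then $\int M(\eta,k)\hat f_1(\eta)\hat f_2(k-\eta)\,d\eta$ is $(2\pi)^3$ times the Fourier transform of $\iint W(y,z)f_1(\cdot-y-z)f_2(\cdot-z)\,dy\,dz$. Hence
\begin{equation}\label{eq:bil}
\Big\|\int M(\eta,k)\hat f_1(\eta)\hat f_2(k-\eta)\,d\eta\Big\|_{L^2(dk)}\le C\|W\|_{L^1}\|f_1\|_{L^2}\|f_2\|_{L^\infty}.
\end{equation}
The norm $\|W\|_{L^1}$ is invariant under linear changes of the variables $(\eta,k)$. It is $O(a)$ if, after such a change, $M$ is supported in a fixed ball and is $O(a)$ in $C^7$.

In the remaining steps we multiply the symbol by a smooth cutoff in $k$, equal to $1$ on $\Sigma_\nu$ and supported in $\nu/2\le|k|\le4\nu$. On the piece indexed by $\mu$, we then have $|\eta|\geq2|k|$. So $|\eta'|\simeq\mu$ and $-\kappa\geq|\eta|^2/2$. In \eqref{eq:bil}, we take for $f_2$ a smooth Littlewood--Paley piece of $h$ at frequency $\mu$, so that $\|f_2\|_{L^\infty}\le C\mu^{-\alpha}$. We take for $f_1$ the sharp Fourier projection of $h$ on the values of $\eta$ that occur, so that $\|f_1\|_{L^2}\le C\mu^{-\alpha}$.

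\textbf{Step 3.} Let $\mu>16N$. Then $|\kappa|/(2rN)\geq|\eta|/(4N)\geq2$, so $M_1=-|\eta||\eta'|$. Put $\phi_0=\hat\phi(\eta/N)$ and $\phi_0'=\hat\phi(\eta'/N)$. Using \eqref{eq:pyth} and $|k|^2=|\eta|^2+|\eta'|^2+2\kappa$, we find
\begin{equation*}
M_1+M_2=|k|^2-\frac{|\eta\times k|^2}{|\eta||\eta'|-\kappa}-|\eta|^2\phi_0'-|\eta'|^2\phi_0-\kappa(\phi_0+\phi_0'-\phi_0\phi_0').
\end{equation*}
Since $\hat\phi$ is a Schwartz function, this is $O(N^2)$ in $C^7$ in the variables $(\eta/\mu,k/\nu)$. By \eqref{eq:bil}, the piece contributes $O(N^2\mu^{-2\alpha})$.

\textbf{Step 4.} Let $16\nu\le\mu\le16N$. In the same variables $M_2$ is $O(\mu^2)$ in $C^7$, so it contributes $O(\mu^{2-2\alpha})$.

For $M_1$, let $\varepsilon=\min(1,\mu/N)$. Take a smooth partition of unity in $k/|k|$, subordinate to caps of radius $\varepsilon$ with bounded overlap. Fix one cap, and use its center as the first coordinate axis. By \eqref{eq:cone}, $\eta$ lies in a double cone of aperture $C\varepsilon$ around this axis. So the symbol is supported in a fixed ball in the variables $(\tilde\eta,\tilde k)$ defined by
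\begin{equation*}
\eta=\mu(\tilde\eta_1,\varepsilon\tilde\eta_2,\varepsilon\tilde\eta_3),\qquad k=\nu(\tilde k_1,\varepsilon\tilde k_2,\varepsilon\tilde k_3).
\end{equation*}
In these variables,
\begin{equation*}
\frac{|\eta|^2}{\mu^2},\qquad\frac{|\eta'|^2}{\mu^2},\qquad\frac{-\kappa}{\mu^2},\qquad\frac{|k|^2}{\nu^2},\qquad\frac{|\eta\times k|^2}{\varepsilon^2\mu^2\nu^2}
\end{equation*}
are polynomials with bounded coefficients. The first four are bounded below on the support. Since $\varepsilon N\le\mu$, the function
\begin{equation*}
\Big(\frac{2rN}{\kappa}\Big)^2=4\,\frac{|\eta\times k|^2}{\varepsilon^2\mu^2\nu^2}\cdot\frac{\nu^2}{|k|^2}\cdot\frac{\mu^4}{\kappa^2}\cdot\frac{\varepsilon^2N^2}{\mu^2}
\end{equation*}
has bounded derivatives. The function $t\mapsto\Phi(t^{-1/2})$ is smooth on $[0,\infty)$, because it is constant near $0$. Hence the localized symbol is $O(\mu^2)$ in $C^7$.

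By \eqref{eq:bil}, the cap contributes at most $C\mu^{2-\alpha}\|f_1\|_{L^2}$, where $\hat f_1$ is the restriction of $\hat h$ to the part of the double cone with $|\eta|\simeq\mu$. Both the caps and the double cones have bounded overlap. Summing the squares over the caps, we find that $M_1$ contributes $O(\mu^{2-2\alpha})$.

The lemma follows, since $\sum_\mu\min(\mu,N)^2\mu^{-2\alpha}\le CN^{2-2\alpha}$.
\end{proof}

\section{Proofs of the theorems}\label{sec:4}

\subsection{Solutions, and uniqueness for a regular ratio}

\begin{proof}[Proof of Theorem \ref{thm:3}]
The triple $(\omega,\tau,\xi_-)$ with $\xi_-=\tau\omega'$ is isotropic. By Lemmas \ref{lem:bad} and \ref{lem:y} and Markov's inequality, with the stated probability $(\omega,\tau)$ is good and $y_-\le N^{\alpha-1/2}$. Lemma \ref{lem:exp} then gives $\|w-e_-\|_{L^2(B(0,1))}\le CN^{-1/2}$. The function $u=\gamma^{-1/2}e^{h^\sharp}e^{\tau\omega\cdot x}w$ is a solution, and $e^{h^\sharp}=1+O(N^{-\alpha})$.
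\end{proof}

Now let $h_1,h_2$ be as in Lemma \ref{lem:ext}, and set
\begin{equation*}
f=h_1-h_2=\tfrac12\1_\Omega\log(\gamma_1/\gamma_2),\qquad H=h_1+h_2 .
\end{equation*}
Let $\Aa$ be the event that $(\omega,\tau)$ is bad for $h_1$ or for $h_2$. For $0<|k|\le N$, define
\begin{equation*}
\pi(k)=\Pp_k(\Aa),\qquad \RR(k)=N^{1-2\alpha}\,\Ee_k\Big(N^{2-2\alpha}+\sum_{j,\pm}\big(y^{(j)}_\pm\big)^2\Big).
\end{equation*}
By Lemmas \ref{lem:bad} and \ref{lem:y},
\begin{equation}\label{eq:sph}
\int_{\mathbb S^2}(\pi+\RR)(t\theta)\,d\theta\le CN^{3-4\alpha}\log^6N\qquad\text{for all }0<t\le N .
\end{equation}

Outside $\Aa$, we have $\tT^{(1)}=\tT^{(2)}$ by Lemma \ref{lem:t}. We expand both sides with Lemma \ref{lem:exp} and take the expectation over the complement of $\Aa$. The terms $\hat h_j(k)$ and $A^{(j)}(k)$ are not random. So, whenever $\pi(k)\le1/2$,
\begin{multline}\label{eq:main}
\big|-|k|^2\hat f(k)+A^{(1)}(k)-A^{(2)}(k)\big|\\
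\le2\big|\Ee_k(B^{(1)}-B^{(2)})\big|+2\,\Ee_k\big(\1_\Aa|B^{(1)}-B^{(2)}|\big)+C\RR(k).
\end{multline}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Choose $\delta$ and $\alpha'$ such that
\begin{equation*}
1-\alpha<\delta<\min(s-1,1/4),\qquad 1-\delta<\alpha'<\alpha .
\end{equation*}
Then $f\in H^{1+\delta}$ and $h_1,h_2\in H^{1-\delta}$.

\textbf{Step 1.} We let $N\to\infty$ in \eqref{eq:main}. Since $\alpha>3/4$, the right side of \eqref{eq:sph} is summable over dyadic $N$. Hence $\pi(k)\to0$ and $\RR(k)\to0$ for almost every $k$. Fix such a $k$.

We have $B^{(1)}-B^{(2)}=B[f,h_1]+B[h_2,f]$. By the Cauchy--Schwarz inequality,
\begin{equation*}
\int|\eta||\eta'||\hat f(\eta)||\hat h_j(\eta')|\,d\eta\le C_k\|f\|_{H^{1+\delta}}\|h_j\|_{H^{1-\delta}}<\infty,
\end{equation*}
and the same holds with $\eta$ and $\eta'$ exchanged. By \eqref{eq:Bbad}, the second term on the right of \eqref{eq:main} tends to $0$. For fixed $\eta\notin\R k$, both $M_1$ and $M_2$ tend to $0$, and $|M_1+M_2|\le C|\eta||\eta'|$. By \eqref{eq:Bmean} and dominated convergence, the first term tends to $0$ as well.

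Finally, \eqref{eq:A} and \eqref{eq:coef} give $A(k)=\widehat{|b|^2}(k)+O_k(N^{2-3\alpha})$. We conclude that, for almost every $k$,
\begin{equation}\label{eq:lim}
-|k|^2\hat f(k)+\lim_{N\to\infty}\int\nabla f^\flat\cdot\nabla H^\flat\,e^{-ik\cdot x}\,dx=0 .
\end{equation}

\textbf{Step 2.} Multiplication by a $C^{\alpha'}$ function is bounded on $H^\delta$, because $\delta<\alpha'$. Also, $C^{\alpha'}$ functions supported in a fixed ball embed in $H^{1-\delta}$. Therefore
\begin{equation*}
I(\varphi,F_1,F_2)=\lr{\Delta F_1,\chi\varphi}+\lr{\chi\varphi\nabla F_1,\nabla F_2}
\end{equation*}
is continuous on $C^{\alpha'}\times H^{1+\delta}\times H^{1-\delta}$. We have $f^\flat\to f$ in $H^{1+\delta}$ and $H^\flat\to H$ in $H^{1-\delta}$. So \eqref{eq:lim} says that the compactly supported distribution $I(\cdot,f,H)$ has vanishing Fourier transform. Hence $I(\varphi,f,H)=0$ for all smooth $\varphi$.

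The smooth functions $\varphi_N=f^\flat e^{H^\flat}$ converge to $fe^H$ in $C^{\alpha'}$. By continuity and an integration by parts,
\begin{equation*}
0=I(fe^H,f,H)=\lim_{N\to\infty}I(\varphi_N,f^\flat,H^\flat)=-\lim_{N\to\infty}\int e^{H^\flat}|\nabla f^\flat|^2\,dx=-\int e^H|\nabla f|^2\,dx .
\end{equation*}
Since $f$ has compact support, $f=0$.
\end{proof}

\subsection{Regularity of the ratio}

\begin{proof}[Proof of Theorem \ref{thm:1}]
We may assume that $10/11<\alpha<1$. Then
\begin{equation*}
\beta=\max\big(10(1-\alpha),1/2\big)<\alpha .
\end{equation*}
We show that $f\in H^s$ for every $s<2-\beta$. Since $2-\beta>2-\alpha$, Theorem \ref{thm:2} then applies.

Let $\nu$ be a large power of $2$, take $N=\nu^5$, and define the exceptional set
\begin{equation*}
E_\nu=\{k\in\Sigma_\nu:\ \pi(k)>1/2\ \text{ or }\ \RR(k)>1/\nu\}.
\end{equation*}

\textbf{Step 1.} We take the $L^2$ norm of \eqref{eq:main} over $\Sigma_\nu\setminus E_\nu$, and estimate each term.
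\begin{itemize}
\item By \eqref{eq:A}, \eqref{eq:coef} and Plancherel's theorem, $\|A^{(j)}\|_{L^2(\Sigma_\nu)}\le CN^{2-2\alpha}$.
\item By Lemma \ref{lem:eff}, $\|\Ee_kB^{(j)}\|_{L^2(\Sigma_\nu)}\le CN^{2-2\alpha}$.
\item By \eqref{eq:Bbad} and \eqref{eq:h}, $\Ee_k(\1_\Aa|B^{(j)}|)\le CN^{2-2\alpha}\pi(k)^{1/2}$. By \eqref{eq:sph} and $\alpha>9/10$, we have $\int_{\Sigma_\nu}\pi\le C\nu^{18-20\alpha}\log^6\nu\le C$.
\item By the definition of $E_\nu$, $\|\RR\|_{L^2(\Sigma_\nu\setminus E_\nu)}\le C\nu^{1/2}$.
\end{itemize}
Since $N^{2-2\alpha}=\nu^{10(1-\alpha)}$, we obtain
\begin{equation}\label{eq:off}
\int_{\Sigma_\nu\setminus E_\nu}|\hat f|^2\,dk\le C\nu^{2\beta-4}.
\end{equation}

\textbf{Step 2.} The set $E_\nu$ is too thin to carry much of $\hat f$. By \eqref{eq:sph} and Markov's inequality, the proportion that it occupies in each sphere $|k|=t$ is at most
\begin{equation*}
C\nu N^{3-4\alpha}\log^6N\le C\nu^{16-20\alpha}\log^6\nu\le C\nu^{-21/10}.
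\end{equation*}
Here we used $20\alpha-16>24/11$. Integrating over the radius, we find $|E_\nu\cap J|\le C\nu^{-1/10}$ for every unit cube $J$.

Suppose that $f\in H^s$ for some $s\geq0$. Since $f=\chi f$, we have $|\hat f|^2\le C|\hat\chi|*|\hat f|^2$. Summing over the cubes $J$ of the unit lattice gives
\begin{equation*}
\sum_J\sup_{k\in J}\,(1+|k|)^{2s}|\hat f(k)|^2\le C\|f\|_{H^s}^2 .
\end{equation*}
Therefore
\begin{equation}\label{eq:on}
\int_{E_\nu}|\hat f|^2\,dk\le C\nu^{-2s-1/10}\|f\|_{H^s}^2 .
\end{equation}

\textbf{Step 3.} We add \eqref{eq:off} and \eqref{eq:on}, and sum over dyadic $\nu$. This shows that $f\in H^s$ implies $f\in H^{s'}$ for every $s'<\min(2-\beta,s+1/20)$. Starting from $s=0$, we reach any exponent less than $2-\beta$ in finitely many steps.
\end{proof}

\subsection{Bad directions do occur}

We close with an example showing that the exceptional event in Lemma \ref{lem:bad} cannot be removed. Let $\chi_0\in C_0^\infty(B(0,1/2),\R)$ have integral $1$, and consider the $C^\alpha$ function
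\begin{equation*}
h(x)=\chi_0(x)\sum_{j\geq0}2^{-\alpha j}\cos(2^jx_1).
\end{equation*}
For $k=(N,0,0)$, we have $\hat h(k)=\frac12N^{-\alpha}+O(N^{-\infty})$. If $\omega\perp k$ and $\tau\in[N,3N]$, then $k$ is a chord of $\CC$, with endpoints $\xi_\pm$. By Lemma \ref{lem:Q}$(iii)$,
\begin{equation*}
\lr{Q\chi e_-,\chi e_+}=-\tfrac12N^{2-\alpha}+O(N^{2-2\alpha}),\qquad \|\chi e_\pm\|_{X^{1/2}}\le CN^{1/2}.
\end{equation*}
The norm in \eqref{eq:good} is thus at least $cN^{1-\alpha}$.

So for large $N$, every circle that has a chord along the first axis is bad. The expansion \eqref{eq:exp} then gives no information on this axis, which is exactly where $\hat h$ is largest. This is why the proof of Theorem \ref{thm:1} discards the set $E_\nu$ and controls $\hat f$ on it through the compact support of $f$.

\begin{thebibliography}{HKL}

\bibitem[AP]{AP} K. Astala and L. P\"aiv\"arinta, Calder\'on's inverse conductivity problem in the plane. Ann. of Math. 163 (2006), 265--299.

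\bibitem[Br1]{Br} R. M. Brown, Global uniqueness in the impedance-imaging problem for less regular conductivities. SIAM J. Math. Anal. 27 (1996), 1049--1056.

\bibitem[Br2]{Br2} R. M. Brown, Recovering the conductivity at the boundary from the Dirichlet to Neumann map: a pointwise result. J. Inverse Ill-Posed Probl. 9 (2001), 567--574.

\bibitem[BT]{BT} R. M. Brown and R. H. Torres, Uniqueness in the inverse conductivity problem for conductivities with $3/2$ derivatives in $L^p$, $p>2n$. J. Fourier Anal. Appl. 9 (2003), 563--574.

\bibitem[Ca]{Ca} A. P. Calder\'on, On an inverse boundary value problem. Seminar on Numerical Analysis and its Applications to Continuum Physics, Soc. Brasil. Mat., Rio de Janeiro (1980), 65--73.

\bibitem[CR]{CR} P. Caro and K. M. Rogers, Global uniqueness for the Calder\'on problem with Lipschitz conductivities. Forum Math. Pi 4 (2016), e2.

\bibitem[Dr]{Dr} A. Drouot, Resonances for random highly oscillatory potentials. arXiv:1703.08140.

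\bibitem[GW]{GW} S. E. Golowich and M. I. Weinstein, Scattering resonances of microstructures and homogenization theory. Multiscale Model. Simul. 3 (2005), 477--521.

\bibitem[Ha]{Ha} B. Haberman, Uniqueness in Calder\'on's problem for conductivities with unbounded gradient. Comm. Math. Phys. 340 (2015), 639--659.

\bibitem[HT]{HT} B. Haberman and D. Tataru, Uniqueness in Calder\'on's problem with Lipschitz conductivities. Duke Math. J. 162 (2013), 497--516.

\bibitem[HKL]{HKL} S. Ham, Y. Kwon and S. Lee, Uniqueness in the Calder\'on problem and bilinear restriction estimates. J. Funct. Anal. 281 (2021).

\bibitem[KV]{KV} R. Kohn and M. Vogelius, Determining conductivity by boundary measurements. Comm. Pure Appl. Math. 37 (1984), 289--298.

\bibitem[Na]{Na} A. I. Nachman, Reconstructions from boundary measurements. Ann. of Math. 128 (1988), 531--576.

\bibitem[No]{No} R. G. Novikov, A multidimensional inverse spectral problem for the equation $-\Delta\psi+(v(x)-Eu(x))\psi=0$. Funct. Anal. Appl. 22 (1988), 263--272.

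\bibitem[PPU]{PPU} L. P\"aiv\"arinta, A. Panchenko and G. Uhlmann, Complex geometrical optics solutions for Lipschitz conductivities. Rev. Mat. Iberoam. 19 (2003), 57--72.

\bibitem[PS]{PS} L. P\"aiv\"arinta and E. Somersalo, Inversion of discontinuities for the Schr\"odinger equation in three dimensions. SIAM J. Math. Anal. 22 (1991), 480--499.

\bibitem[PV]{PV} F. Ponce-Vanegas, A bilinear strategy for Calder\'on's problem. Rev. Mat. Iberoam. 37 (2021).

\bibitem[SU]{SU} J. Sylvester and G. Uhlmann, A global uniqueness theorem for an inverse boundary value problem. Ann. of Math. 125 (1987), 153--169.

\end{thebibliography}

\end{document}
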